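\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\parag}[1]{\medskip\noindent{\bf #1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\QP}{\mathrm{QP}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}

\title{\bf Stable Polynomials without Positivity:\\ Counting and Optimization up to the Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard algorithms for counting with stable polynomials, from capacity relaxations to Markov chains, need nonnegative coefficients. For signed or complex coefficients the general tool is Barvinok's interpolation method. Its running time is exponential in a power of $1/\delta$, where $\delta$ is the distance to the zeros.

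We show that stability alone suffices, down to inverse polynomial distance. Let $g$ be a complex polynomial in $m$ variables, of degree at most $N$ in each, given by an evaluation oracle and without zeros in the polydisk of radius $1+\delta$. We give a randomized algorithm that approximates the Grace--Walsh--Szeg\H{o} polarization of $g$, at any point of the unit polydisk and with relative error $\eps$. It runs in time $s^{O(\log s)}\poly(1/\eps)$, where $s=2mN/\delta$.

This gives quasi-polynomial approximation schemes for the matching polynomial and the ferromagnetic Ising model at inverse polynomial distance from the Heilmann--Lieb line and the Lee--Yang circle. On those curves both problems are $\#P$-hard. The same holds for Suzuki--Fisher quantum spin systems with a sign problem, and for determinantal point processes of polynomial norm under matching constraints. Finally, we compute every root of an expected characteristic polynomial of a strongly Rayleigh distribution to inverse polynomial accuracy. This turns the corresponding interlacing family arguments into quasi-polynomial time algorithms.
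\end{abstract}

\tableofcontents

\section{Introduction}

Straszak and Vishnoi \cite{SV17} singled out two tasks for a polynomial $g=\sum_\alpha g_\alpha z^\alpha$, given by an evaluation oracle, and a family $\cB$ of subsets of $[m]$:
\begin{enumerate}
\item {\bf Counting.} Compute $\sum_{S\in\cB}g_S$. This is the pairing $\sum_S g_Sh_S$ of $g$ with the generating polynomial $h$ of $\cB$.
\item {\bf Optimization.} Find a good member of $\cB$, as measured by the polynomial.
\end{enumerate}
Their guarantees rest on two hypotheses on $g$: it is stable, and its coefficients are nonnegative. The second makes their relaxation convex. In later work it also makes Markov chains available. However, some of the best known sums of this kind have exponential cancellation, and stability is the only structure they offer. We ask whether stability alone makes them tractable.

\parag{Partition Functions with Complex Weights.}
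The zeros of the ferromagnetic Ising model lie on the unit circle \cite{LY52}, and those of the matching polynomial on the real line \cite{HL72}. Both theorems can be proved by pairing stable polynomials, as can the quantum circle theorem of Suzuki and Fisher \cite{SF71}. At suitable points on these curves approximation is $\#P$-hard \cite{BGPR22,BGGS21}. At constant distance from them it is easy on bounded degree graphs \cite{PR17,LSS19,BGGS21}. At inverse polynomial distance these algorithms take exponential time.

\parag{Expected Characteristic Polynomials.}
The method of interlacing families \cite{MSS15a,MSS15b,AO14} produces a basis $S$ of a matroid for which $\sum_{a\in S}v_av_a^*$ has a good spectrum. It follows a root of an expected characteristic polynomial. That polynomial is a signed pairing of a stable polynomial with a determinantal one, and its coefficients are $\#P$-hard to compute. The difficulty of finding its roots is what makes the method nonconstructive.

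\parag{Related prior work.}
For nonnegative coefficients, capacity estimates the pairing within a simply exponential factor \cite{Gur06,SV17,AO17,AOV21}. Chen and Liu \cite{CL26} recently gave an FPRAS in the multiaffine log-concave case; see also \cite{Ope26} for two matroids. For the largest coefficient of a multiaffine stable polynomial over a matroid, a simply exponential approximation algorithm appears in \cite{BLSX26}. All of these results use positivity.

Without positivity, the closest work is Barvinok's interpolation method \cite{Bar16,PR17}. It needs about $\delta^{-1}\log(s/\eps)$ Taylor coefficients, and each further coefficient multiplies the running time. For interlacing families, Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS18} approximate the largest root from the top coefficients, which gives rounding in time $2^{\tilde O(m^{1/3})}$ at constant accuracy. Recent algorithms for Weaver's problem, such as \cite{Kat26}, replace these roots by other potentials. For quantum spin systems, Markov chains apply to certain sign-free ferromagnets \cite{BG17}, and interpolation was used in \cite{HMS20}. Networks of zero-free tensors are studied in \cite{WBGL26}.

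\parag{Our contribution.}
We reduce the dependence on $1/\delta$ from exponential to quasi-polynomial, for arbitrary complex coefficients and with only an evaluation oracle. The main observation is that a zero-free sum can always be rewritten, one variable at a time, as a sum with almost no cancellation. The right rewriting depends on the absolute values of the partial sums, and we obtain these by a recursion of logarithmic depth.

\subsection{Statement and Overview of Our Results}

Let $\C_N[z]$ denote the univariate polynomials of degree at most $N$. We call $\hat Z$ an \emph{$\eps$-approximation} of $Z\in\C$ if $|\hat Z-Z|\le\eps|Z|$. Throughout, $0<\delta,\eps\le1$. We write $\QP(s)$ for $s^{O(\log s)}\poly(b/\eps)$, where $b$ is the bit length of the input. All algorithms are randomized and succeed with probability at least $3/4$.

\begin{definition}[Gate]
A \emph{gate} of degree $N\ge 1$ is a linear functional $L:\C_N[z]\to\C$ with $L(1)=1$, such that $Lr\neq0$ whenever $r\in\C_N[z]$ has no zeros in the closed unit disk. It is specified by its moments $L(z^k)$, $0\le k\le N$.
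\end{definition}

By the Grace--Walsh--Szeg\H{o} theorem, evaluating the polarization of $r$ at $N$ points of the closed unit disk is a gate. This theorem underlies the closure properties of stable polynomials, and our main result is an algorithmic form of it.

\begin{theorem}[Counting]\label{thm:main}
Let $g\in\C[z_1,\dots,z_m]$ have degree at most $N_j\le N$ in $z_j$, and suppose that $g(z)\ne0$ whenever $|z_j|<1+\delta$ for all $j$. Let $L_j$ be a gate of degree $N_j$ acting on $z_j$. Then
$$Z=(L_1\otimes\cdots\otimes L_m)\,g$$
is nonzero. Given an evaluation oracle for $g$, it can be $\eps$-approximated in time $\QP(2mN/\delta)$.
\end{theorem}

The proof appears in Section~\ref{sec:counting}. It has three steps.

First, a gate can be written as a quadrature rule $Lr=\sum_xc_xr(x)$ in many ways. Any fixed rule may lose a constant factor to cancellation in each variable, and hence an exponential factor overall. We show that for each zero-free $q$ there is a rule, exact for \emph{all} $r$, with $\sum_x|c_xq(x)|\approx|Lq|$. It can be found by a linear program from the values $|q(x)|$ alone.

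Second, suppose that a \emph{guide} supplies the absolute values of the partial sums within a factor $1\pm O(1/m)$. Sampling one node per variable then gives an unbiased estimator of $Z$ whose absolute value is at most $2|Z|$. So a guide of moderate accuracy yields any desired accuracy.

Third, we rescale the variables that have not been sampled by a parameter $t\in[0,1]$. The guide at $t$ is extrapolated from accurate estimates at smaller values of $t$. Each extrapolation advances a constant fraction of the distance to the zeros, so $O(\log s)$ levels are enough. It also amplifies errors polynomially. Without correction these losses would compound, but the sampler restores the accuracy at every level.

Several ingredients are classical. The inequality behind the first step is Bernstein's majorization principle \cite{RS02}. We combine it with the representation of functionals by point evaluations \cite{RS61} and a Bernstein inequality for rational functions \cite{BE95}. Boosting a crude estimate by sampling goes back to Sinclair and Jerrum \cite{SJ89} for positive sums. Choosing a contour to reduce cancellation is a known heuristic in physics \cite{ABBW22}. The extrapolation follows Barvinok \cite{Bar16}. What is new here is their combination into a recursion that provably removes the cancellation.

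The first consequence is the counting problem above with complex coefficients.

\begin{corollary}[Pairings]\label{cor:pair}
Let $g,h\in\C[z_1,\dots,z_m]$ be multiaffine, without zeros in the open unit polydisk, and given by evaluation oracles. If $|t|\le1-\delta$, then $\sum_Sg_Sh_St^{|S|}$ can be $\eps$-approximated in time $\QP(2m/\delta)$.
\end{corollary}

\begin{theorem}[Partition Functions]\label{thm:part}
Let $G$ be a simple graph on $[n]$ with edge weights $w_e\in[0,1]$. Let $M$ range over its matchings, and let $V(M)$ be the set of vertices that $M$ covers. Each of the following can be $\eps$-approximated in time $\QP(2n/\delta)$.
\begin{enumerate}
\item {\bf Matching Polynomial.} $\sum_M(-1)^{|M|}w^Mx^{n-2|M|}$, for any $x\in\C$ with $|\im x|\ge\delta$.
\item {\bf Ising Model.} $\sum_{S\subseteq[n]}\prod_{v\in S}\tau_v\prod_{e\in\partial S}w_e$, for any $\tau_v\in\C$ with $|\tau_v|\le1-\delta$.
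\item {\bf Determinants under Matching Constraints.} $\sum_Mw^M\det(A_{V(M),V(M)})$, for any positive semidefinite $A$ with $\|A\|\le1/\delta$.
\end{enumerate}
\end{theorem}

No bound on the degrees is needed. In part 3 all terms are nonnegative, but the family of sets $V(M)$ is not a matroid in general. Already for two disjoint pairs, the capacity of \cite{SV17} has an unbounded gap. When $A$ is a multiple of the identity, part 3 is the monomer--dimer problem of \cite{JS89}. For general $A$ we know of no earlier approximation scheme.

For the next result, consider these operators on one or two qubits, where $|\omega|=1$:
\begin{gather*}
|0\rangle\langle0|,\qquad F_\omega=\omega|0\rangle\langle1|+\bar\omega|1\rangle\langle0|,\qquad
E_\omega=(|00\rangle+\omega|11\rangle)(\langle00|+\bar\omega\langle11|),\\
S_\omega=|00\rangle\langle00|+|11\rangle\langle11|+\omega|01\rangle\langle10|+\bar\omega|10\rangle\langle01|.
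\end{gather*}
Up to multiples of the identity, their nonnegative combinations include the anisotropic Heisenberg models of \cite{SF71}. Arbitrary phases create a sign problem for the usual Monte Carlo methods.

\begin{theorem}[Quantum Spin Systems]\label{thm:quantum}
Let $H=-\sum_{a=1}^kJ_aP_a$ act on $n$ qubits, where $J_a\ge0$ and each $P_a$ is one of the operators above. Then $\tr e^{-H}$ can be $\eps$-approximated by a classical algorithm in time $\QP(n+k+\sum_aJ_a+1/\eps)$.
\end{theorem}

By scaling $H$, this covers inverse polynomial temperatures. It therefore also gives the ground energy to inverse polynomial accuracy when the couplings are polynomially bounded.

We now turn to optimization. For vectors $v_1,\dots,v_m\in\C^d$ and a distribution $\mu$ on subsets of $[m]$, put
$$A_S=\sum_{a\in S}v_av_a^*,\qquad \chi_\mu(y)=\E_{S\sim\mu}\det(yI-A_S).$$
Let $\lambda_j(\cdot)$ denote the $j$-th largest root or eigenvalue.

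\begin{theorem}[Optimization]\label{thm:opt}
Let $\mu$ be a strongly Rayleigh distribution on $k$-subsets of $[m]$, given by an evaluation oracle for its generating polynomial. Suppose that $A_{[m]}\preceq I$. In time $\QP(2md/\eps)$ one can compute all roots of $\chi_\mu$ within additive error $\eps$. In the same time, for any given $j$, one can find $S,S'$ in the support of $\mu$ with
$$\lambda_j(A_S)\le\lambda_j(\chi_\mu)+\eps,\qquad \lambda_j(A_{S'})\ge\lambda_j(\chi_\mu)-\eps .$$
\end{theorem}

Independent random vectors with finite support correspond to a product distribution on the bases of a partition matroid. So the theorem applies to the $2$-lifts of \cite{MSS15a}, the partitions of \cite{MSS15b} and the spectrally thin bases of \cite{AO14}. Any bound on a root of $\chi_\mu$ is attained algorithmically, with inverse polynomial loss, however the bound was proved.

\subsection{Discussion}
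Our algorithm is not polynomial time, and we do not know whether a polynomial time algorithm exists. Each of the $O(\log s)$ levels costs a polynomial factor. The hardness results cited above show that some margin $\delta>0$ is necessary. For nonnegative multiaffine stable polynomials and matroids, the FPRAS of \cite{CL26} is faster and needs no margin. In part 3 of Theorem~\ref{thm:part} the margin appears as a bound on $\|A\|$, so we do not obtain a scheme for the sum over perfect matchings alone.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:counting} proves Theorem~\ref{thm:main}, Corollary~\ref{cor:pair} and Theorem~\ref{thm:part}. Section~\ref{sec:opt} proves Theorem~\ref{thm:opt}, and Appendix~\ref{sec:quantum} proves Theorem~\ref{thm:quantum}.

\section{Preliminaries}\label{sec:prelim}

\parag{Polynomials.}
We write $\D$ for the open unit disk and $\T$ for the unit circle. The coefficient of $z^\alpha$ in $g$ is $g_\alpha$. For a set $S$, the coefficients of $\prod_{j\in S}z_j$ and $\prod_{j\in S}z_j^2$ are $g_S$ and $g_{2S}$. If $g$ and $h$ are multiaffine, then $(gh)_{2S}=g_Sh_S$.

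\parag{Polarization.}
The polarization of $r\in\C_N[z]$ is the unique symmetric multiaffine polynomial in $N$ variables whose diagonal is $r$. Explicitly, it is $\sum_kr_ke_k(\zeta)/\binom Nk$, where $e_k$ is the elementary symmetric polynomial. By uniqueness, it commutes with affine changes of variable.

\begin{fact}[Grace--Walsh--Szeg\H{o}, see \cite{RS02}]\label{fact:gws}
If $r\in\C_N[z]$ has no zeros in a closed disk containing $\zeta_1,\dots,\zeta_N$, then its polarization is nonzero at $(\zeta_1,\dots,\zeta_N)$.
\end{fact}

We also use the gate
\begin{equation}\label{eq:asano}
r\mapsto r_0+\tau r_N\qquad(|\tau|\le1),
\end{equation}
which corresponds to Asano's contraction \cite{Asa70}. It is a gate because $|r_N|<|r_0|$ when all roots of $r$ lie outside the closed unit disk.

\parag{Strongly Rayleigh Distributions.}
A polynomial is \emph{stable} if it has no zeros with all imaginary parts positive. A distribution $\mu$ is \emph{strongly Rayleigh} if $g_\mu(z)=\sum_S\mu(S)z^S$ is stable. This class is closed under conditioning on the presence or absence of an element, and under scaling a variable by a positive number \cite{BBL09}.

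\begin{fact}[see {\cite[Theorem 2.7]{MSS22}}]\label{fact:inter}
Let $f_0,f_1$ be monic of the same degree, and suppose that all their convex combinations are real-rooted. Then the $j$-th largest root of each convex combination lies between $\lambda_j(f_0)$ and $\lambda_j(f_1)$.
\end{fact}

\parag{Model of Computation.}
Inputs and oracle queries lie in $\Q[\ii]$. Oracle answers are exact, with length polynomial in $b$ and the length of the query. We treat random choices with rational probabilities as exact, since they can be simulated with exponentially small error. Success probabilities are amplified by taking medians, of real and imaginary parts separately if needed.

\section{Counting}\label{sec:counting}

In Sections~\ref{ssec:partial}--\ref{ssec:proof} we work under the hypotheses of Theorem~\ref{thm:main} and set
$$R=1+\delta,\qquad s=2mN/\delta,\qquad \eta=1/(8m).$$
Fix a finite set $X\subset\T\cap\Q[\ii]$ such that every point of $\T$ is within distance $\eta\delta/(32N)$ of $X$. The points $\pm(k+\ii l)/(k-\ii l)$ with integers $|l|\le k$ have this property for some $k=O(s)$. Hence $|X|=O(s)$.

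\subsection{Partial Contractions}\label{ssec:partial}

For $0\le j\le m$, $\xi\in\C^j$ and $t\in\C$, define
$$Z(\xi;t)=(L_{j+1}\otimes\cdots\otimes L_m)\,g(\xi_1,\dots,\xi_j,tz_{j+1},\dots,tz_m).$$
Our target is $Z(\emptyset;1)$. Two cases are single oracle calls: $Z(\xi;t)=g(\xi)$ when $j=m$, and $Z(\xi;0)=g(\xi,0,\dots,0)$.

Write $L^t$ for the functional $r\mapsto L[r(tz)]$. If $L$ is a gate and $|t|\le1$, then $L^t$ is a gate. For $j<m$,
\begin{equation}\label{eq:rec}
Z(\xi;t)=L_{j+1}^t\,q,\qquad\text{where}\quad q(x)=Z(\xi,x;t)\in\C_{N_{j+1}}[x].
\end{equation}

\begin{lemma}\label{lem:nonzero}
If $|t|<R$ and all coordinates of $\xi$ have absolute value less than $R$, then $Z(\xi;t)\ne0$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. The case $j=m$ is the hypothesis on $g$. For $j<m$, the polynomial $q$ in \eqref{eq:rec} has no zeros in $|x|<R$. So $q(tz)$ has none in $|z|\le1$, and the gate does not vanish on it.
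\end{proof}

\subsection{Quadrature without Cancellation}

\begin{lemma}\label{lem:quad}
Let $L$ be a gate of degree $n\le N$, and let $q\in\C_n[z]$ have no zeros in $|z|<R$. There are complex numbers $(c_x)_{x\in X}$ such that
$$Lr=\sum_{x\in X}c_xr(x)\quad\text{for all }r\in\C_n[z],\qquad\text{and}\qquad\sum_{x\in X}|c_xq(x)|\le(1+\eta)|Lq|.$$
\end{lemma}
\begin{proof}
Fix $r\in\C_n[z]$. Put $F=r/q$ and $M=\max_\T|F|$.

\emph{Majorization.} If $|\lambda|>M$, then $r-\lambda q$ has no zeros in the closed unit disk, by the maximum principle. So $Lr\ne\lambda Lq$ for every such $\lambda$. Since $Lq\neq0$, it follows that
\begin{equation}\label{eq:major}
|Lr|\le M|Lq|.
\end{equation}

\emph{Discretization.} The function $w^nr(1/w)\big/\overline{q(\bar w)}$ is holomorphic on the closed unit disk, and its absolute value on $\T$ is at most $M$. Applying the maximum principle at $w=1/z$ gives
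$$|r(z)|\le M|z|^n|q(1/\bar z)|\qquad(|z|\ge1).$$
Let $\kappa=\delta/(8N)$ and $1\le|z|\le1+\kappa$. Then $|z-1/\bar z|\le2\kappa$. Every root $a$ of $q$ satisfies $|z-a|\ge7\delta/8$, so
$$\frac{|1/\bar z-a|}{|z-a|}\le1+\frac2{7N}.$$
There are at most $N$ roots, and therefore $|F(z)|\le Me^{1/8}e^{2/7}\le2M$.

Thus $|F|\le2M$ on the disk of radius $1+\kappa$. Cauchy's estimate gives $|F'|\le16NM/\delta$ on the closed unit disk. By the choice of $X$,
\begin{equation}\label{eq:net}
\max_X|F|\ge(1-\eta/2)M\ge M/(1+\eta).
\end{equation}

\emph{Duality.} By \eqref{eq:major} and \eqref{eq:net}, the map $(r(x)/q(x))_{x\in X}\mapsto Lr$ is a well-defined linear functional on a subspace of $\ell_\infty(X)$. Its norm is at most $(1+\eta)|Lq|$. Extend it to $\ell_\infty(X)$ with the same norm, by the Hahn--Banach theorem. The extension is given by a vector $(d_x)$ with $\sum_x|d_x|\le(1+\eta)|Lq|$. Take $c_x=d_x/q(x)$.
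\end{proof}

To find such a rule, we write complex numbers as nonnegative combinations of the points of $X$. Given a gate $L$ of degree $n\le N$ and positive rationals $(U_x)_{x\in X}$, consider the linear program
\begin{equation}\label{eq:lp}
\begin{aligned}
V=\min\ &\sum_{x,\omega\in X}y_{x,\omega}U_x\\
\text{s.t.}\ &\sum_{x,\omega\in X}y_{x,\omega}\,\omega\,x^k=L(z^k),\qquad 0\le k\le n,\\
&y\ge0 .
\end{aligned}
\end{equation}
Each equality stands for two real equations. The constraints do not involve $U$. The constraint with $k=0$ forces $V>0$.

\begin{lemma}\label{lem:lp}
Program \eqref{eq:lp} is feasible. If $q$ is as in Lemma~\ref{lem:quad} and $U_x\le e^\eta|q(x)|$ for all $x\in X$, then $V\le e^{3\eta}|Lq|$.
\end{lemma}
\begin{proof}
In every direction, the support function of $X$ is at least $1-\eta/2$. So the convex hull of $X$ contains the disk of radius $1/(1+\eta)$. Hence each $c_x$ from Lemma~\ref{lem:quad} can be written as $\sum_\omega y_{x,\omega}\omega$ with $y\ge0$ and $\sum_\omega y_{x,\omega}=(1+\eta)|c_x|$. This $y$ is feasible, and taking $q=1$ shows that a feasible point always exists. Under the assumption on $U$, its value is at most $(1+\eta)^2e^\eta|Lq|\le e^{3\eta}|Lq|$.
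\end{proof}

\subsection{Sampling with a Guide}

Fix a rational $t\in[0,1]$. A \emph{guide at $t$} is a procedure, possibly randomized, that takes a sequence $\xi$ of at most $m$ points of $X$ and returns a positive rational $U$. The answer is \emph{good} if
$$\big|\log U-\log|Z(\xi;t)|\big|\le\eta .$$

\parag{Procedure $\textsc{Sample}(\xi,t)$.} Set $W=1$. While the length $j$ of $\xi$ is less than $m$, do the following.
\begin{enumerate}
\item For each $x\in X$, ask the guide about $(\xi,x)$ and call the answer $U_x$.
\item Compute an optimal vertex $y$ of \eqref{eq:lp} for the gate $L_{j+1}^t$, with value $V$.
\item Choose a pair $(x,\omega)$ with probability $y_{x,\omega}U_x/V$.
\item Multiply $W$ by $\omega V/U_x$ and append $x$ to $\xi$.
\end{enumerate}
When $\xi$ has length $m$, output $W\cdot g(\xi)$.

\begin{lemma}\label{lem:sample}
Suppose that the guide always gives good answers. Then the output $Y$ of $\textsc{Sample}(\xi,t)$ satisfies $\E Y=Z(\xi;t)$ and $|Y|\le2|Z(\xi;t)|$, where $\xi$ denotes the input sequence.
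\end{lemma}
\begin{proof}
We track the product $W\cdot Z(\xi;t)$ as the procedure runs. It starts at the desired value and ends at $Y$.

Consider one iteration, and let $q$ be as in \eqref{eq:rec}. By Lemma~\ref{lem:nonzero}, $q$ has no zeros in $|x|<R$. The iteration multiplies the tracked product by
$$\frac{\omega V}{U_x}\cdot\frac{q(x)}{L^t_{j+1}q}.$$
Condition on the past and on the guide's answers in this iteration. The expectation of the multiplier is then
$$\frac{1}{L_{j+1}^tq}\sum_{x,\omega}y_{x,\omega}\,\omega\,q(x)=1,$$
by the constraints of \eqref{eq:lp}. Its absolute value is at most $e^{4\eta}$, since $V\le e^{3\eta}|L^t_{j+1}q|$ by Lemma~\ref{lem:lp} and $|q(x)|\le e^\eta U_x$.

So the tracked product is a martingale whose absolute value grows by a factor of at most $e^{4\eta m}=e^{1/2}<2$.
\end{proof}

\subsection{Constructing the Guide}

Set
$$t_*=\frac{\eta}{4mN},\qquad K=\Big\lceil\log_2\frac{4mN}\eta\Big\rceil,\qquad \eps_0=\frac{\eta}{8\cdot11^K}.$$
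Then $K=O(\log s)$, and both $1/t_*$ and $1/\eps_0$ are $s^{O(1)}$. For $t\in(0,1]$ and $0\le i\le K$, define
$$\sigma=\tfrac14\min(t,R-t),\qquad t_i=t-\sigma\Big(1+\frac iK\Big),\qquad \beta_i=\prod_{\substack{0\le l\le K\\ l\ne i}}\frac{K+l}{l-i}.$$
The nodes $t_i$ lie in $[t/2,\,t-\sigma]$. The $\beta_i$ are the Lagrange coefficients for extrapolating from these nodes to $t$.

\begin{lemma}\label{lem:extra}
Let $\xi$ be a sequence of at most $m$ points of $X$, and put $u(\tau)=\log|Z(\xi;\tau)|$.
\begin{enumerate}
\item If $0\le t\le t_*$, then $|u(t)-u(0)|\le\eta/2$.
\item If $0<t\le1$ and $|\hat u_i-u(t_i)|\le2\eps_0$ for all $i$, then $|u(t)-\sum_i\beta_i\hat u_i|\le\eta/2$.
\item The function $\Phi(t)=t/(R-t)$ satisfies $\Phi(t_i)\le\frac45\Phi(t)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
As a function of $\tau$, $Z(\xi;\tau)$ is a polynomial of degree at most $mN$. By Lemma~\ref{lem:nonzero}, all its roots $a$ have $|a|\ge R$. Since $u(\tau)$ is a constant plus $\sum_a\log|\tau-a|$, we have
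$$|u^{(k)}(\tau)|\le\frac{mN\,(k-1)!}{(R-t)^k}\qquad(0\le\tau\le t,\ k\ge1).$$
The case $k=1$ gives $|u(t)-u(0)|\le2mNt\le\eta/2$ for $t\le t_*$. This is part 1.

For part 2, the remainder formula for polynomial interpolation gives
$$\Big|u(t)-\sum_i\beta_iu(t_i)\Big|\le mN\Big(\frac{2\sigma}{R-t}\Big)^{K+1}\le mN2^{-K}\le\frac\eta4 .$$
Moreover,
$$\sum_i|\beta_i|\le\sum_i\frac{(2K)^K}{i!\,(K-i)!}=\frac{(4K)^K}{K!}\le11^K .$$
So replacing $u(t_i)$ by $\hat u_i$ adds an error of at most $2\eps_011^K=\eta/4$.

For part 3, either $\sigma=t/4$ and $t_i\le\frac34t$, or $\sigma=(R-t)/4$ and $R-t_i\ge\frac54(R-t)$. In both cases the other factor of $\Phi$ also decreases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

\parag{Procedure $\textsc{Estimate}(\xi,t,\eps)$.} Output the average of $n=\lceil32/\eps^2\rceil$ independent runs of $\textsc{Sample}(\xi,t)$. The guide answers a query $\xi'$ as follows, using fresh randomness each time.
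\begin{itemize}
\item If $t\le t_*$, return $|g(\xi',0,\dots,0)|$, rounded to a rational within a factor $e^{\eta/2}$.
\item If $t>t_*$, then for each $0\le i\le K$ run $\textsc{Estimate}(\xi',t_i,\eps_0)$ independently $\nu$ times, and let $M_i$ be the median of the absolute values of the outputs. Return $\exp(\sum_i\beta_i\log M_i)$, rounded to a rational within a factor $e^{\eta/2}$. If some $M_i$ is zero, return $1$.
\end{itemize}
Here $\nu=O(\log(s/\eps))$ is an odd integer specified below. The algorithm of Theorem~\ref{thm:main} is $\textsc{Estimate}(\emptyset,1,\eps)$.

\parag{Depth.}
We have $\Phi(1)=1/\delta$. By Lemma~\ref{lem:extra}, each recursive call multiplies $\Phi$ by at most $4/5$. Once $\Phi(t)\le t_*/2$, we have $t\le t_*$ and the recursion stops. So its depth is $O(\log s)$.

\parag{Correctness.}
We show by induction on the depth that $\textsc{Estimate}(\xi,t,\eps)$ returns an $\eps$-approximation of $Z(\xi;t)$ with probability at least $3/4$.

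If $t\le t_*$, every answer of the guide is good, by part 1 of Lemma~\ref{lem:extra}. Let $t>t_*$. By induction and the Chernoff bound, each $M_i$ is an $\eps_0$-approximation of $|Z(\xi';t_i)|$, except with probability $e^{-\Omega(\nu)}$. When this holds for all $i$, each $\log M_i$ has error at most $2\eps_0$. The answer is then good, by part 2 of Lemma~\ref{lem:extra}. At most $nm|X|$ queries are made. We choose $\nu$ so that the probability of any answer being bad is at most $1/8$.

Now consider an idealized execution in which each bad answer is replaced by a good one. It agrees with the real execution with probability at least $7/8$. By Lemma~\ref{lem:sample}, its $n$ independent samples have mean $Z(\xi;t)$ and absolute value at most $2|Z(\xi;t)|$. By Chebyshev's inequality, their average fails to be an $\eps$-approximation with probability at most $4/(n\eps^2)\le1/8$. This completes the induction. Also $Z\ne0$, by Lemma~\ref{lem:nonzero}.

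\parag{Running Time.}
The top call makes $\poly(s/\eps)$ recursive calls. Every other call has accuracy $\eps_0$ and makes $s^{O(1)}$ recursive calls. So the total number of calls, linear programs and oracle queries is $s^{O(\log s)}\poly(1/\eps)$. All oracle queries lie in $(X\cup\{0\})^m$, and their answers have length $\poly(s,b)$.

It remains to bound bit lengths. The parameter $t$ has length $\poly(s,b)$ throughout. Suppose that $B\ge\poly(s,b)$ bounds the length of all numbers received by a call below the top. Since $\sum_i|\beta_i|\le s^{O(1)}$, the guide's answers can be taken to have length $s^{O(1)}B$. The same bound holds for the vertices and values of the linear programs, for the samples, and for their average. So lengths grow by a factor $s^{O(1)}$ per level, and by a factor $\poly(s/\eps)$ at the top. Each step takes time polynomial in these lengths, and the total is $\QP(s)$.\qed

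\subsection{Application to Pairings and Partition Functions}

\begin{proof}[Proof of Corollary~\ref{cor:pair}]
Let $\rho=1-\delta/2$, so that $|t|\le\rho^2$. The polynomial $p(z)=g(\rho z)h(\rho z)$ has degree at most two in each variable. It has no zeros in the open polydisk of radius $1+\delta/2$. Applying the gate $r\mapsto r_0+(t/\rho^2)r_2$ to every variable gives
$$\sum_S(t/\rho^2)^{|S|}p_{2S}=\sum_Sg_Sh_St^{|S|}.$$
Now use Theorem~\ref{thm:main}.
\end{proof}

For half-planes we use the following form of the theorem.

\begin{lemma}\label{lem:half}
Let $0<\gamma\le1$ be rational. Let $p\in\C[z_1,\dots,z_m]$ have degree at most two in each variable, and suppose that $p(z)\neq0$ whenever $\im z_j>-\gamma$ for all $j$. Then
$$\Gamma(p)=\sum_S(-1)^{|S|}p_{2S}$$
is nonzero. Given an evaluation oracle for $p$, it can be $\eps$-approximated in time $\QP(2m/\gamma)$.
\end{lemma}
\begin{proof}
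In each variable, $\Gamma$ acts as $r\mapsto r_0-r_2$, which is the polarization at $(1,-1)$. Substitute $z_j=\ii/\gamma+\rho z_j'$ with $\rho=1/\gamma+\gamma/2$. Since $1+1/\gamma^2\le\rho^2$, the points $\pm1$ correspond to points of the closed unit disk. By Fact~\ref{fact:gws}, the functional becomes a gate.

Put $\delta=\gamma/(2\rho)$, so that $\gamma^2/3\le\delta\le1$. If $|z_j'|<1+\delta$, then $\im z_j>-\gamma$. Hence Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:part}]
For parts 1 and 3, introduce a variable $z_e$ for each edge. For $e=\{u,v\}$ with $u<v$, set $a_{ue}=1$ and $a_{ve}=w_e$. Put $\ell_v=\sum_{e\ni v}a_{ve}z_e$. If $\im z_e>-\delta/n$ for all $e$, then $\im\ell_v>-\delta$ for all $v$.

For a set $M$ of edges, the coefficient of $\prod_{e\in M}z_e^2$ in $\prod_{v\in T}\ell_v$ equals $w^M$ if $M$ is a matching with $V(M)=T$. Otherwise it is zero.

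\emph{Part 1.} By conjugation we may assume that $\im x\ge\delta$. The polynomial $p=\prod_v(x+\ell_v)$ satisfies Lemma~\ref{lem:half} with $\gamma=\delta/n$, and $\Gamma(p)$ is the matching polynomial.

\emph{Part 3.} Let $\Lambda=\mathrm{diag}(\ell_v)$ and
$$p=\det(I-\ii\Lambda A)=\sum_T(-\ii)^{|T|}\det(A_{T,T})\prod_{v\in T}\ell_v .$$
Then $\Gamma(p)$ is the desired sum. Also $p=\det(I-\ii A^{1/2}\Lambda A^{1/2})$. The Hermitian part of this last matrix is $I+A^{1/2}(\im\Lambda)A^{1/2}$, which is positive definite when all $\im\ell_v>-\delta$. So Lemma~\ref{lem:half} applies with $\gamma=\delta/n$.

\emph{Part 2.} An isolated vertex contributes a factor $1+\tau_v$, so assume there are none. For $w\in[0,1]$ and $z\in\D$,
$$|1+wz|^2-|w+z|^2=(1-w^2)(1-|z|^2)\ge0 .$$
Since $1+wz\neq0$, it follows that
\begin{equation}\label{eq:edge}
1+w(z+z')+zz'\ne0\qquad(z,z'\in\D).
\end{equation}
Let $p(z)=\prod_{e=\{u,v\}}(1+w_e(z_u+z_v)+z_uz_v)$, and let $N_v$ be the degree of $v$ in $G$. The coefficient of $\prod_{v\in S}z_v^{N_v}$ in $p$ is $\prod_{e\in\partial S}w_e$.

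Put $\rho=1-\delta/n$, so that $\rho^{N_v}\ge1-\delta\ge|\tau_v|$. The polynomial $p(\rho z)$ has no zeros in the open polydisk of radius $1+\delta/n$. Apply Theorem~\ref{thm:main} to it, using the gate \eqref{eq:asano} of degree $N_v$ with parameter $\tau_v/\rho^{N_v}$ at each vertex.
\end{proof}

\section{Optimization}\label{sec:opt}

Throughout this section, $\mu$ and $v_1,\dots,v_m$ are as in Theorem~\ref{thm:opt}.

\subsection{Locating the Roots}

The identity in the next proof is essentially due to Anari and Oveis Gharan \cite{AO14}.

\begin{lemma}\label{lem:chi}
All roots of $\chi_\mu$ lie in $[0,1]$. If $0<\gamma\le1$ and $\im x\ge\gamma$, then $\chi_\mu(x^2)$ can be $\eps$-approximated in time $\QP(2md/\gamma)$.
\end{lemma}
\begin{proof}
Consider the multiaffine polynomials
$$G(z)=g_\mu(x\mathbf 1+z),\qquad D(z)=\det\Big(xI+\sum_az_av_av_a^*\Big).$$
Suppose that $\im z_a>-\gamma$ for all $a$. Then $G(z)\ne0$ by stability. Also $D(z)\neq0$, because $A_{[m]}\preceq I$ makes the imaginary part of the matrix positive definite.

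Let $\Delta_T$ be the Gram determinant of $(v_a)_{a\in T}$. By homogeneity and the Cauchy--Binet formula,
$$G_T=x^{k-|T|}\Pr_{S\sim\mu}[T\subseteq S],\qquad D_T=x^{d-|T|}\Delta_T,$$
and
$$\det(yI-A_S)=\sum_{T\subseteq S}(-1)^{|T|}y^{d-|T|}\Delta_T .$$
Hence
$$\Gamma(GD)=\sum_T(-1)^{|T|}G_TD_T=x^{k-d}\chi_\mu(x^2).$$
Lemma~\ref{lem:half} gives the algorithm. It also shows that $\chi_\mu(x^2)\neq0$ whenever $\im x>0$, so all roots of $\chi_\mu$ are real and nonnegative. Finally, $\chi_\mu(y)>0$ for $y>1$.
\end{proof}

\begin{lemma}\label{lem:roots}
All roots of $\chi_\mu$ can be computed within additive error $8\eps$ in time $\QP(2md/\eps)$.
\end{lemma}
\begin{proof}
The monic polynomial $P(x)=\chi_\mu(x^2)$ has $2d$ real roots $\rho_1\ge\dots\ge\rho_{2d}$ in $[-1,1]$. For $j\le d$ we have $\lambda_j(\chi_\mu)=\rho_j^2$. Put $\gamma=\eps/(4d)$, and for real $a$ define
$$\theta(a)=\frac1\pi\sum_{l=1}^{2d}\arg(a+\ii\gamma-\rho_l),$$
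with each argument in $(0,\pi)$. Then $\pi\theta(a)$ is a continuous argument of $P(a+\ii\gamma)$. It satisfies $|\pi\theta'|\le2d/\gamma$ and $0<\pi\theta(2)\le1/2$.

Take a grid in $[-2,2]$ that starts at $2$ and has spacing $\gamma/(2d)$. By Lemma~\ref{lem:chi} and amplification, we obtain $\frac1{10}$-approximations of $P(a+\ii\gamma)$ at all grid points. They determine $\pi\theta(a)$ modulo $2\pi$ within $0.11$. Consecutive values of $\pi\theta$ differ by at most $1$, so the multiples of $2\pi$ can be recovered one after another, starting at $a=2$. This gives estimates $\hat\theta$ with $|\hat\theta-\theta|\le0.04$ on the grid.

A root at distance at least $\eps$ from $a$ contributes to $\theta(a)$ an amount within $\gamma/(\pi\eps)$ of $1$ if it lies to the right of $a$. If it lies to the left, it contributes at most $\gamma/(\pi\eps)$. Since $2d\gamma/(\pi\eps)<0.16$,
$$a\le\rho_j-\eps\ \Rightarrow\ \theta(a)\ge j-0.16,\qquad a\ge\rho_j+\eps\ \Rightarrow\ \theta(a)\le j-0.84 .$$
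So the largest grid point with $\hat\theta\ge j-\frac12$ is within $2\eps$ of $\rho_j$. Its square is within $8\eps$ of $\lambda_j(\chi_\mu)$.
\end{proof}

\subsection{Application to Interlacing Families}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
The first assertion is Lemma~\ref{lem:roots}, after rescaling $\eps$.

To find $S$, we decide the elements of $[m]$ in order. Let $\nu$ be $\mu$ conditioned on the decisions made so far. It is strongly Rayleigh and supported on $k$-sets. Its generating polynomial can be evaluated as follows. Set the variables of the rejected elements to zero, and multiply those of the $r$ accepted elements by a new variable $y$. Extract the coefficient of $y^r$ by univariate interpolation, and normalize by the value at $\mathbf 1$. The same computation tells us whether a decision has positive probability.

If only one decision for the next element has positive probability, take it. Otherwise let $\nu_0$ and $\nu_1$ be the two conditional distributions. Every proper mixture of them arises from $\nu$ by scaling one variable, and so is strongly Rayleigh. By Lemma~\ref{lem:chi}, all convex combinations of $\chi_{\nu_0}$ and $\chi_{\nu_1}$ are real-rooted. Fact~\ref{fact:inter} gives
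$$\min_{c\in\{0,1\}}\lambda_j(\chi_{\nu_c})\le\lambda_j(\chi_\nu).$$
Estimate both roots within $\eps/(2m)$, each with failure probability at most $1/(32m)$, and take the decision with the smaller estimate. The $j$-th root increases by at most $\eps/m$.

After $m$ steps, $\nu$ is concentrated on one set $S$, and $\chi_\nu$ is the characteristic polynomial of $A_S$. Thus $\lambda_j(A_S)\le\lambda_j(\chi_\mu)+\eps$. Taking the larger estimate at each step gives $S'$.
\end{proof}

\begin{thebibliography}{ABBW22}\small
\bibitem[ABBW22]{ABBW22} A. Alexandru, G. Ba\c{s}ar, P. Bedaque, N. Warrington. Complex paths around the sign problem. \emph{Rev. Mod. Phys.}, 2022.
\bibitem[AO14]{AO14} N. Anari, S. Oveis Gharan. The Kadison--Singer problem for strongly Rayleigh measures and applications to asymmetric TSP. arXiv:1412.1143.
\bibitem[AO17]{AO17} N. Anari, S. Oveis Gharan. A generalization of permanent inequalities and applications in counting and optimization. \emph{STOC}, 2017.
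\bibitem[AOSS18]{AOSS18} N. Anari, S. Oveis Gharan, A. Saberi, N. Srivastava. Approximating the largest root and applications to interlacing families. \emph{SODA}, 2018.
\bibitem[AOV21]{AOV21} N. Anari, S. Oveis Gharan, C. Vinzant. Log-concave polynomials I. \emph{Duke Math. J.}, 2021.
\bibitem[Asa70]{Asa70} T. Asano. Theorems on the partition functions of the Heisenberg ferromagnets. \emph{J. Phys. Soc. Japan}, 1970.
\bibitem[Bar16]{Bar16} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.
\bibitem[BBL09]{BBL09} J. Borcea, P. Br\"and\'en, T. Liggett. Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.}, 2009.
\bibitem[BE95]{BE95} P. Borwein, T. Erd\'elyi. \emph{Polynomials and Polynomial Inequalities}. Springer, 1995.
\bibitem[BG17]{BG17} S. Bravyi, D. Gosset. Polynomial-time classical simulation of quantum ferromagnets. \emph{Phys. Rev. Lett.}, 2017.
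\bibitem[BGG\v{S}21]{BGGS21} I. Bez\'akov\'a, A. Galanis, L. A. Goldberg, D. \v{S}tefankovi\v{c}. The complexity of approximating the matching polynomial in the complex plane. \emph{ACM Trans. Comput. Theory}, 2021.
\bibitem[BGPR22]{BGPR22} P. Buys, A. Galanis, V. Patel, G. Regts. Lee--Yang zeros and the complexity of the ferromagnetic Ising model on bounded-degree graphs. \emph{Forum Math. Sigma}, 2022.
\bibitem[BLSX26]{BLSX26} N. Bansal, W. Li, M. Singh, Y. Xu. Iterative rounding for determinant maximization and real stable polynomials. arXiv:2612.11506.
\bibitem[CL26]{CL26} X. Chen, K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724.
\bibitem[Gur06]{Gur06} L. Gurvits. Hyperbolic polynomials approach to Van der Waerden/Schrijver--Valiant like conjectures. \emph{STOC}, 2006.
\bibitem[HL72]{HL72} O. Heilmann, E. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 1972.
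\bibitem[HMS20]{HMS20} A. Harrow, S. Mehraban, M. Soleimanifar. Classical algorithms, correlation decay, and complex zeros of partition functions of quantum many-body systems. \emph{STOC}, 2020.
\bibitem[JS89]{JS89} M. Jerrum, A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.}, 1989.
\bibitem[Kat26]{Kat26} T. Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913.
\bibitem[LSS19]{LSS19} J. Liu, A. Sinclair, P. Srivastava. The Ising partition function: zeros and deterministic approximation. \emph{J. Stat. Phys.}, 2019.
\bibitem[LY52]{LY52} T. D. Lee, C. N. Yang. Statistical theory of equations of state and phase transitions II. \emph{Phys. Rev.}, 1952.
\bibitem[MSS15a]{MSS15a} A. Marcus, D. Spielman, N. Srivastava. Interlacing families I. \emph{Ann. of Math.}, 2015.
\bibitem[MSS15b]{MSS15b} A. Marcus, D. Spielman, N. Srivastava. Interlacing families II. \emph{Ann. of Math.}, 2015.
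\bibitem[MSS22]{MSS22} A. Marcus, D. Spielman, N. Srivastava. Interlacing families III. \emph{Israel J. Math.}, 2022.
\bibitem[Ope26]{Ope26} OpenAI. Approximate counting of common bases of two matroids. Preprint, github.com/openai/math, 2026.
\bibitem[PR17]{PR17} V. Patel, G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.}, 2017.
\bibitem[RS61]{RS61} T. Rivlin, H. Shapiro. A unified approach to certain problems of approximation and minimization. \emph{J. SIAM}, 1961.
\bibitem[RS02]{RS02} Q. Rahman, G. Schmeisser. \emph{Analytic Theory of Polynomials}. Oxford, 2002.
\bibitem[SF71]{SF71} M. Suzuki, M. Fisher. Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models. \emph{J. Math. Phys.}, 1971.
\bibitem[SJ89]{SJ89} A. Sinclair, M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. \emph{Inform. and Comput.}, 1989.
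\bibitem[SV17]{SV17} D. Straszak, N. K. Vishnoi. Real stable polynomials and matroids: optimization and counting. \emph{STOC}, 2017.
\bibitem[WBGL26]{WBGL26} B. Wong, S. Bravyi, D. Gosset, Y. Liu. Lee--Yang tensors and Hamiltonian complexity. Preprint, 2026.
\end{thebibliography}

\appendix
\section{Quantum Spin Systems}\label{sec:quantum}

We prove Theorem~\ref{thm:quantum}. Following Asano \cite{Asa70} and Suzuki and Fisher \cite{SF71}, we write the trace as a pairing of zero-free polynomials. The \emph{symbol} of an operator $A$ on qubits is the multiaffine polynomial
$$A(z,w)=\sum_{x,y}\langle x|A|y\rangle z^xw^y .$$

\begin{lemma}\label{lem:symbol}
Let $P$ be one of the operators in Theorem~\ref{thm:quantum}, and let $0\le\tau\le1$. The symbol of $I+\tau P$ has no zeros in the open unit polydisk.
\end{lemma}
\begin{proof}
Each qubit on which $P$ does not act contributes a nonzero factor $1+z_iw_i$. For $P=|0\rangle\langle0|$, the remaining factor is $1+\tau+zw$. For $P=F_\omega$, it is the polynomial \eqref{eq:edge} with weight $\tau$, in the variables $\bar\omega z$ and $\omega w$.

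For $S_\omega$ and $E_\omega$, the remaining factor is
$$(1+ab)(1+cd)+\tau(1+ad)(1+cb).$$
Here $(a,b,c,d)$ equals $(z_1,w_1,\omega z_2,\bar\omega w_2)$ for $S_\omega$, and $(z_1,w_1,\bar\omega w_2,\omega z_2)$ for $E_\omega$. It is nonzero if $\tau=0$.

If it vanished for some $\tau>0$, then
$$\frac{(1+ab)(1+cd)}{(1+ad)(1+cb)}$$
would be a negative real number. This is the cross-ratio of the points $a,c,-1/b,-1/d$ of the Riemann sphere. They would then lie on a common circle, on which $\{-1/b,-1/d\}$ separates $a$ from $c$. That is impossible. The intersection of this circle with $\D$ is connected, contains $a$ and $c$, and contains neither $-1/b$ nor $-1/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Let $J=\sum_aJ_a$, and let $C$ be a large absolute constant. Put
$$M=\lceil C(1+J)^2/\eps\rceil,\qquad \delta=\frac{\eps}{CnkM},\qquad t=1-\delta .$$
Let $D$ be the diagonal operator with entries $t^{2|x|}$, where $|x|$ is the Hamming weight. Define
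$$A_a=I+J_aP_a/M,\qquad B=A_1D\,A_2D\cdots A_kD .$$
Since $\|P_a\|\le2$ and $\|D-I\|\le2n\delta$,
$$\|B-e^{-H/M}\|=O(J^2/M^2+nk\delta)=O(\eps/(CM)).$$
For $C$ large enough, we therefore have $B=e^{-H/M}(I+E)$ with $\|E\|\le\eps/(8M)$.

Expand $\tr B^M$. By H\"older's inequality for Schatten norms, a term with $j$ factors $E$ has absolute value at most
$$\|E\|^j\,\|e^{-H/M}\|_M^M=\|E\|^j\tr e^{-H}.$$
Consequently,
$$|\tr B^M-\tr e^{-H}|\le(e^{\eps/8}-1)\tr e^{-H}\le\tfrac\eps4\tr e^{-H}.$$

It remains to approximate $\tr B^M$. List the $kM$ factors $A_a$ of $B^M$ as $A^{(1)},\dots,A^{(kM)}$. Give the $l$-th factor its own vectors of variables $z_l,w_l\in\C^n$, and read $l$ modulo $kM$. Set
$$g=\prod_lA^{(l)}(z_l,w_l),\qquad h=\prod_l\prod_{i=1}^n(1+w_{l,i}z_{l+1,i}).$$
Both polynomials are multiaffine and can be evaluated in polynomial time. Neither has zeros in the open unit polydisk; for $g$ this is Lemma~\ref{lem:symbol}.

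In the pairing $\sum_Sg_Sh_St^{|S|}$, the polynomial $h$ identifies the column index $y$ of each factor with the row index of the next. The powers of $t$ contribute $t^{2|y|}$ for each such index. So the pairing equals $\tr B^M$. Corollary~\ref{cor:pair}, with accuracy $\eps/4$, completes the proof.
\end{proof}

\end{document}
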